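\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.2in, right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}

\title{Undecidability of PL embedding\\ 2-dimensional complexes in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simplicial complex \emph{PL embeds} in $\R^d$ if one of its subdivisions embeds linearly.

{\bf Theorem.} {\it (a) No algorithm decides whether a finite 2-dimensional complex PL embeds in $\R^4$.

(b) The problem stays undecidable for complexes that are known to almost embed in $\R^4$ and to PL embed in a homology 4-sphere.}

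The lower bound known before was NP hardness (Matou\v{s}ek--Tancer--Wagner).
We give a reduction from Hilbert's tenth problem, in which the unknowns become exponents in a balanced group presentation.
The main tool is a version of the Gerstenhaber--Rothaus theorem, proved by real algebraic geometry.
It produces $\SU(2)$-representations of the complement of an arbitrary PL link of 2-spheres in $S^4$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the algorithmic problem of embedding 2-dimensional complexes in $\R^4$.
This is the case in which the van Kampen obstruction fails to be complete \cite{FKT}, and the first case for which embeddability \cite{MTW} and almost embeddability \cite{ST} were shown to be NP hard.
We show that the embeddability problem has no algorithmic solution at all.

All complexes are finite, and we do not distinguish a complex from its body.
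Manifolds, embeddings, disks and spheres are piecewise linear (PL).
Embeddings are not assumed to be locally flat.

A complex $K$ {\bf PL embeds} in $\R^d$ if some subdivision of $K$ has a simplexwise linear injective map to $\R^d$.
It {\bf almost embeds} in $\R^d$ if it has a map to $\R^d$ under which disjoint simplices have disjoint images.
A {\bf homology 4-sphere} is a closed 4-manifold with the integral homology of $S^4$.

\begin{theorem}\label{t:main}
\begin{itemize}
\item[$(a)$] There is no algorithm that decides whether a given 2-dimensional complex PL embeds in $\R^4$.
\item[$(b)$] There is no such algorithm even if the input is promised to PL embed in some homology 4-sphere, and all its subdivisions are promised to almost embed in $\R^4$.
\end{itemize}
\end{theorem}

\begin{remark*}
Here are three consequences.

(1) A complex PL embeds in $S^d$ if and only if its cone PL embeds in $S^{d+1}$ (for `if', take the link of the apex).
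Hence PL embeddability in $\R^d$ of complexes of dimension at most $k$ is undecidable for all fixed $d\ge4$ and $k\ge d-2$.

(2) PL embeddable complexes can be enumerated by an algorithm.
So the 2-complexes that do not PL embed in $\R^4$ cannot be enumerated.
In particular, no effective sequence of computable obstructions is complete for this problem.

(3) As in \cite[Corollary 1.2]{MTW}, no computable function of the size of a PL embeddable 2-complex bounds the size of its smallest subdivision that embeds linearly in $\R^4$.
The lower bound in \cite{FK} for this \emph{refinement complexity} is exponential.
\end{remark*}

\paragraph{Motivation and background.}
Matou\v{s}ek, Tancer and Wagner \cite{MTW} began the systematic study of the complexity of PL embeddability of $k$-complexes in $\R^d$.
For $k=1$, $d=2$ this is graph planarity.
For $d=2k\ge6$ the van Kampen obstruction gives a polynomial algorithm.
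For $d=3$ the problem is decidable \cite{MSTW}.
For $4\le d\le\frac{3k}2+1$ it is NP hard, and for $d\ge5$, $k\in\{d-1,d\}$ it is undecidable \cite{MTW}.
Decidability for $k=2$, $d=4$ was left open in \cite{MTW}.
Skopenkov and Tancer \cite{ST} extended the NP hardness to almost embeddings; see also \cite{Al}.

Undecidability in codimension greater than one has been approached in two ways.
Filakovsk\'y, Wagner and Zhechev \cite{FWZ} announced it for $8\le d\le\frac{3k+1}2$, using Hilbert's tenth problem as in \cite{CKM}.
Their argument needs a certain linking number to be $\pm1$, whereas it is only known to be odd; this gap is explained in \cite[\S3]{Sk}.
Freedman and Krushkal \cite[\S2]{FK} used the word problem in codimension two, for $d\ge5$ and with a subcomplex whose embedding is \emph{prescribed}.
They point out what goes wrong otherwise: one controls the nilpotent quotients of the group of the complement, but not the group itself.

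Dimension four adds a third difficulty.
There is no Whitney trick, so an algebraic solution does not by itself give an embedding.
We have to deal with all three difficulties.

Theorem \ref{t:main}(b) concerns the following properties, compared in \cite{ST}:

(E) $K$ PL embeds in $\R^4$;

(AE) $K$ almost embeds in $\R^4$;

(EM) the deleted product of $K$ has an equivariant map to $S^3$.

\noindent
We have $(E)\Rightarrow(AE)\Rightarrow(EM)$, and neither implication can be reversed; see \cite{SS} and the discussion in \cite[\S1]{ST}.
By Theorem \ref{t:main}(b), the difference between (E) and (AE) is itself undecidable.
So it is invisible to all obstructions to almost embeddability, including the simplicial obstructions of Arone and Krushkal \cite{AK}.
The theorem also gives 2-complexes that embed in a homology 4-sphere but not in $S^4$.
For 3-manifolds such examples are due to McDonald \cite{Mc}.

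\paragraph{Proof technique.}
We write down a balanced group presentation $P(n)$ whose relators contain unknown integer exponents $n$.
If $n$ encodes a solution of a given Diophantine system, then $P(n)$ can be trivialized by Andrews--Curtis moves.
Otherwise its group has a non-trivial homomorphism to $\SU(2)$.

Next we construct one 2-complex $K$, independent of $n$, which embeds for every $n$ in the boundary of a 5-dimensional handlebody modelled on $P(n)$.
If $P(n)$ can be trivialized, then this boundary is $S^4$.
Thus no double points ever have to be removed.
The passage from presentations to 4-manifolds is due to Markov \cite{Mar} and Andrews--Curtis \cite{AC}.

Conversely, the complex $K$ contains disjoint 2-spheres, one for each relator.
Any embedding of $K$ in $S^4$ determines exponents $n$ for which the relators of $P(n)$ become meridians of these spheres.
We show that every $\SU(2)$-representation of the group of $P(n)$ comes from a representation of the complement of the spheres.
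The latter kills the meridians, so it is trivial because $S^4$ is simply connected.

The van Kampen--Flores complex and the Stallings theorem \cite{St} are used as in Freedman--Krushkal--Teichner \cite{FKT}.
The new ingredients are the presentations $P(n)$ and Lemmas \ref{l:ext} and \ref{l:gadget} below.

\medskip
By a {\bf system} $\Phi$ we mean a finite set of equations of the forms
$$t_i=1,\qquad t_i+t_j=t_l,\qquad t_it_j=t_l$$
in integer unknowns $t_1,\dots,t_N$.
Every Diophantine equation can be rewritten as a system by adding unknowns.
So solvability of systems is undecidable, by the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}.
Therefore Theorem \ref{t:main} is implied by the following result.

\begin{theorem}\label{t:kphi}
There is an algorithm that assigns to each system $\Phi$ a 2-dimensional complex $K(\Phi)$ with the following properties.
\begin{itemize}
\item[$(a)$] $K(\Phi)$ PL embeds in $\R^4$ if and only if $\Phi$ has an integer solution.
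\item[$(b)$] $K(\Phi)$ PL embeds in a homology 4-sphere, and every subdivision of $K(\Phi)$ almost embeds in $\R^4$.
\end{itemize}
\end{theorem}

The lower central series of a group $\Gamma$ is defined by $\gamma_1\Gamma=\Gamma$ and $\gamma_{c+1}\Gamma=[\gamma_c\Gamma,\Gamma]$.

\begin{lemma}[Extension; proved in \S\ref{s:su2}]\label{l:ext}
Let $\varphi\colon F\to\Gamma$ be a homomorphism from a free group of finite rank to a finitely generated group.
Suppose that $\varphi(F)$ normally generates $\Gamma$, and that $\varphi$ induces isomorphisms $F/\gamma_cF\to\Gamma/\gamma_c\Gamma$ for all $c$.
Then every homomorphism $F\to\SU(2)$ equals $\rho\circ\varphi$ for some homomorphism $\rho\colon\Gamma\to\SU(2)$.
\end{lemma}

Gerstenhaber and Rothaus \cite{GR} extend representations by a degree argument when one adds equally many generators and relators.
We have no such presentation of $\Gamma$.
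Instead we use the modulo 2 fundamental class of the variety of representations of $\Gamma$.
Real representation varieties were used in 4-dimensional topology, in a related spirit, by Gordon \cite{Go} and Agol \cite{Ag}.

A {\bf meridian} of a 2-dimensional polyhedron $A\subset S^4$ is the boundary of a disk that meets $A$ in exactly one point, near which $A$ and the disk look like two transverse planes.

\begin{lemma}[Meridian gadget; proved in \S\ref{s:gadget}]\label{l:gadget}
There is a 2-complex $L$ containing a 2-sphere $S$ and a disk $E$ with boundary $C$, such that $E\cap S$ is one interior point of $E$ and the following holds.
\begin{itemize}
\item[$(a)$] $L$ embeds in $S^4$. For some embedding there is an annulus in $S^4$ that meets $L$ only in its boundary circle $C$, and whose other boundary circle is a meridian of $L$ at a point of $S$.
\item[$(b)$] For every embedding $L\to S^4$ the linking number of $C$ and $S$ is $\pm1$.
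\end{itemize}
\end{lemma}

Part (b) rests on the fact that a product of two independent $\lambda$-th powers is usually not a $\lambda$-th power.
Avramidi and Nguyen-Phan \cite{AN} used this phenomenon, in another form, to obstruct PL embeddings in $\R^4$.

\paragraph{On other kinds of embeddings.}
Our proof of the `only if' part of Theorem \ref{t:kphi}(a) uses links of points, so it applies to PL embeddings only.
We make no claim about topological embeddings.
By Theorem \ref{t:kphi}(b), the complexes $K(\Phi)$ give no information on the complexity of almost embeddability.

\section{Proof of Theorem \ref{t:kphi}}\label{s:pr}

A 2-complex embeds in $\R^4$ if and only if it embeds in $S^4$, so we work in $S^4$.
After adding an unknown, we may assume that $\Phi$ contains the equation $t_1=1$ and the equations $t_1t_j=t_j$ for all $j\le N$.
Number the equations of $\Phi$ by $e=1,\dots,s$.
Those of the form $t_it_j=t_l$ are called \emph{multiplicative}.

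\paragraph{Definition of the presentations $P(n)$.}
Put
$$\beta(a,b):=aba(bab)^{-1},\qquad \ell(a,b):=(ab)^3a^{-6}.$$
In the trefoil group $\langle a,b\mid\beta(a,b)\rangle$ the element $(ab)^3$ is central.
So the longitude $\ell(a,b)$ commutes with $a$ in this group.

We use two kinds of letters.
\begin{itemize}
\item The \emph{generators} are $a,b,x$, letters $a_e,b_e$ for each equation $e$, and a letter $v_e$ for each multiplicative equation $e$.
\item The \emph{powers} are $X_1,\dots,X_N$ with \emph{base} $x$, then $Y_1,\dots,Y_N$ with base $a$, and $V_e$ with base $v_e$ for each multiplicative equation $e$.
\end{itemize}
To an equation $e$ assign the word
$$w_e:=\begin{cases}
X_ix^{-1}&\text{if $e$ is }t_i=1,\\
X_iX_jX_l^{-1}&\text{if $e$ is }t_i+t_j=t_l,\\
V_eY_j^{-1}X_l^{-1}&\text{if $e$ is }t_it_j=t_l.
\end{cases}$$
The \emph{relators} are the following words:
$$\begin{array}{lll}
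R^1:=\beta(a,b),\qquad& R^2:=x^{-1}\ell(a,b),\qquad& R^3_e:=v_e^{-1}X_ia\quad\text{if $e$ is }t_it_j=t_l,\\[4pt]
R^4_e:=\beta(a_e,b_e),\qquad& R^5_e:=a_e^{-1}w_e,& R^6:=a^{-1}\ell(a_1,b_1)\cdots\ell(a_s,b_s).
\end{array}$$
There are as many relators as generators.
Denote this number by $k$, the relators by $r_1,\dots,r_k$, and the free group on the generators by $F$.

Let $n$ be a function that assigns an integer $n(g)$ to each power $g$.
Replace each power $g$ by $z^{n(g)}$, where $z$ is the base of $g$.
This turns $r_i$ into an element $r_i(n)\in F$.
Let $P(n)$ be the presentation with relators $r_1(n),\dots,r_k(n)$, and let $G(n)$ be its group.

\paragraph{Definition of a reducible presentation.}
A presentation is \emph{reducible} if the following moves turn it into the empty presentation.
\begin{itemize}
\item[(M1)] Replace a relator $r$ by a word that is conjugate to $r$ or to $r^{-1}$ in the group defined by the other relators.
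\item[(M2)] If a relator is a generator $z$, then delete this relator and this generator, and erase $z$ from the other relators.
\end{itemize}

\begin{lemma}[proved in \S\ref{s:su2}]\label{l:pres}
\begin{itemize}
\item[$(a)$] The group $G(n)$ is perfect for every $n$.
\item[$(b)$] If $\Phi$ has a solution, then $P(n)$ is reducible for some $n$.
\item[$(c)$] If $\Phi$ has no solution, then for every $n$ there is a non-trivial homomorphism $G(n)\to\SU(2)$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:kphi}: construction of $K(\Phi)$]
For a generator $z$ let $B_z$ be a wedge of circles, one for each power with base $z$.
(It is a point if there are no such powers.)
Put
$$T:=\bigvee_z\,(S^1\times B_z),$$
and denote the wedge point by $o$.
Regard the generator $z$ as the loop $S^1\times\{o\}$ in $S^1\times B_z$, and a power with base $z$ as the corresponding circle of $\{o\}\times B_z$.
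Thus $T$ is the standard 2-complex of the presentation whose only relations say that each power commutes with its base.
Each relator $r_i$ is a loop in the 1-skeleton of $T$.

Take copies $L_i\supset S_i,E_i,C_i$, $i=1,\dots,k$, of the complex from Lemma \ref{l:gadget}, and orient the circles $C_i$.
The complex $K(\Phi)$ is obtained from $T\sqcup L_1\sqcup\dots\sqcup L_k$ by adding $k$ annuli.
One end of the $i$-th annulus is attached along the loop $r_i$, and the other end is identified with $C_i$.
The complex $L$ is fixed, so a triangulation of $K(\Phi)$ can be computed from $\Phi$.
\end{proof}

\begin{lemma}\label{l:annulus}
Let $Q$ be a subcomplex of dimension at most 2 in a triangulated 4-manifold $M$, and let $\omega\colon S^1\to Q$ be a closed edge path.
Then there is a map $h\colon S^1\times[0,1]\to M$ with $h(\cdot,0)=\omega$ that embeds $S^1\times(0,1]$ in $M-Q$.
\end{lemma}

\begin{proof}
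For each passage of $\omega$ along an edge, take a thin triangle based on this edge.
Its apex is a generic point near the midpoint of the edge, inside a 4-simplex containing the edge.
These triangles meet $Q$ only in their bases, and meet each other only in $Q$.

Take a small conical neighbourhood of a vertex $v$.
Its boundary 3-sphere meets the union of $Q$ and the triangles in a graph.
For each passage of $\omega$ through $v$, the free sides of the two consecutive triangles give two points of this graph.
Join them by an arc in the 3-sphere.
By general position we may choose these arcs pairwise disjoint, with interiors disjoint from the graph.
The triangles and the cones from the vertices over the arcs, taken in cyclic order, form the required annulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kphi}(a): the `if' part]
Take any $n$.
We first embed $K(\Phi)$ in the boundary of a 5-dimensional handlebody $W(n)$ with presentation $P(n)$.

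Let $W_1$ be the orientable 5-dimensional handlebody with one 0-handle and $k$ 1-handles.
Put $M:=\partial W_1$ and identify $\pi_1M$ with $F$.
Represent the generators $z$ by disjoint circles in $M$, with disjoint neighbourhoods $S^1\times D^3$, where $S^1=\R/\Z$.
Embed $B_z$ in $D^3$.
Take a map $\psi_z\colon B_z\to S^1$ that sends the wedge point to $0$ and has degree $n(g)$ on the circle $g$.
Then
$$(\theta,y)\mapsto(\theta+\psi_z(y),\,y)$$
embeds $S^1\times B_z$ in the neighbourhood of $z$.
Join the base points of these $k$ pieces by a tree, otherwise disjoint from them, so that the based loop $z$ represents $z\in F$.
Contracting this tree to a point does not change $M$ \cite{Co}.
We obtain an embedding $T\subset M$ in which $r_i$ represents $r_i(n)$.

Using Lemma \ref{l:annulus} $k$ times, attach disjoint annuli to $T$ inside $M$ along $r_1,\dots,r_k$.
Let $m_i$ be the free boundary circle of the $i$-th annulus.
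Also take 5-balls $D^5_i$.
In $\partial D^5_i$ take the complex $L_i$ together with the annulus of Lemma \ref{l:gadget}(a), and let $m_i'$ be its free boundary circle.

Take small regular neighbourhoods $N_i$ of $m_i$ in $M$, and $N_i'$ of $m_i'$ in $\partial D^5_i$.
Each of them is homeomorphic to $S^1\times D^3$.
The annulus meets $\partial N_i$ in a circle that crosses a sphere $\{*\}\times S^2$ exactly once.
By the 3-dimensional light bulb trick, the homeomorphism can be chosen to take this circle to $S^1\times\{*\}$.
The same holds for $N_i'$.
So there is a homeomorphism $N_i'\to N_i$ that matches the two oriented circles.
Glue $D^5_i$ to $W_1$ by this homeomorphism, for each $i$, and call the result $W(n)$.

Circles in $S^4$ are unknotted, so we have attached a 2-handle along each $m_i$.
Thus $W(n)$ is a handlebody with presentation $P(n)$.
Its boundary contains $T$ and all the $L_i$.
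The parts of the two annuli lying outside $\Int N_i$ and $\Int N_i'$ form one annulus from $r_i$ to $C_i$.
Hence
\begin{equation}\label{e:emb}
K(\Phi)\text{ embeds in }\partial W(n)\text{ for every }n.
\end{equation}

Now suppose that $\Phi$ has a solution.
By Lemma \ref{l:pres}(b), choose $n$ such that $P(n)$ is reducible.
Then $W(n)$ is a 5-ball, whatever the framings of the 2-handles are.
We recall the argument \cite{AC}.
Let $W'$ be the handlebody with one 2-handle omitted.
Then $\pi_1\partial W'\cong\pi_1W'$ is the group defined by the other relators.
Homotopic circles in a 4-manifold are ambient isotopic.
So (M1) is realized by an isotopy of the attaching circle in $\partial W'$.
If a relator is a generator $z$, then the attaching circle is isotopic to one that crosses the belt sphere of the 1-handle $z$ exactly once.
These two handles cancel, which realizes (M2).
In the end only the 0-handle remains.

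So $\partial W(n)\cong S^4$, and we are done by \eqref{e:emb}.
\end{proof}

For the converse we need some facts about complements.
A \emph{theta} is a union of three disks that have a common boundary and are otherwise disjoint.
Let $A\subset S^4$ be either a theta or a disjoint union of 2-spheres.
Its \emph{sheets} are the interiors of the disks, or the spheres, respectively.
A sheet is connected, and it is locally flat outside a finite set.
So all meridians of one sheet are conjugate up to inversion.
Put
$$\pi:=\pi_1(S^4-A),\qquad\Gamma(A):=\pi\Big/\bigcap_c\gamma_c\pi.$$
The groups $\pi$ and $\Gamma(A)$ are finitely generated, and they have the same lower central quotients.
By Alexander duality their abelianization $H_1(S^4-A)\cong H^2(A)$ is free abelian.

\begin{lemma}\label{l:compl}
\begin{itemize}
\item[$(a)$] The meridians normally generate $\Gamma(A)$.
\item[$(b)$] If a homomorphism from a free group to $\Gamma(A)$ is an isomorphism on abelianizations, then it is an isomorphism on all lower central quotients.
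\item[$(c)$] Suppose that the class of $z\in\Gamma(A)$ in the abelianization is primitive. Then every element commuting with $z$ is a power of $z$.
\item[$(d)$] Suppose that a disk in $S^4$ meets $A$ in exactly one point, which is interior to the disk and lies on a sheet. Then the boundary of the disk is conjugate in $\Gamma(A)$ to a power of a meridian of this sheet.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Every loop in $S^4-A$ bounds a singular disk in $S^4$ that is in general position with respect to $A$.

(b) The Stallings theorem \cite{St} says that a group homomorphism which is bijective on $H_1(\,\cdot\,;\Z)$ and surjective on $H_2(\,\cdot\,;\Z)$ is bijective on all lower central quotients.
We have $H_2(S^4-A)\cong H^1(A)=0$, and so $H_2(\pi)=0$.
Lift the given homomorphism to $\pi$ and apply the theorem.

(c) Write $\Gamma=\Gamma(A)$.
Complete the class $\bar z$ of $z$ to a basis of the abelianization.
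By (b) and the Magnus--Witt theorem \cite[Chapter 5]{MKS}, the graded Lie ring $\bigoplus_c\gamma_c\Gamma/\gamma_{c+1}\Gamma$ is free on this basis.
So it lies in the free associative ring on the same basis.

Let $g$ commute with $z$.
Multiplying $g$ by a power of $z$, we may assume that the $\bar z$-coordinate of its class is zero.
Suppose that $g\ne1$.
Then $g\in\gamma_c\Gamma-\gamma_{c+1}\Gamma$ for some $c$.
The image of $g$ in $\gamma_c\Gamma/\gamma_{c+1}\Gamma$ commutes with $\bar z$ in the free associative ring.
Hence it is a non-zero multiple of $\bar z^{\,c}$.
For $c=1$ this contradicts our assumption.
For $c>1$ such a multiple is not a Lie element, which is again a contradiction.

(d) Take a small conical neighbourhood $D^4$ of the intersection point.
The boundary of the disk is homotopic in $S^4-A$ to a loop in $D^4-A$.
The pair $(D^4,D^4\cap A)$ is the cone over a knot, so $J:=\pi_1(D^4-A)$ is a knot group.
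Its abelianization is cyclic and generated by a meridian.
Hence $\gamma_2J=\gamma_cJ$ for all $c\ge2$.
So $\gamma_2J$ maps trivially to $\Gamma(A)$, and the image of $J$ is generated by a meridian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kphi}(a): the `only if' part]
Suppose that $K(\Phi)\subset S^4$.
Put $A:=S_1\sqcup\dots\sqcup S_k$ and $\Gamma:=\Gamma(A)$.
Let $\mu_i$ be a meridian of $S_i$.
The complex $T$ and the annuli are disjoint from $A$.
So all generators and powers define elements of $\Gamma$, and each power commutes with its base.

By Lemma \ref{l:compl}(d), applied to $E_i$, the circle $C_i$ is conjugate in $\Gamma$ to a power of $\mu_i$.
The exponent is the linking number of $C_i$ and $S_i$ up to sign, so it is $\pm1$ by Lemma \ref{l:gadget}(b).
The $i$-th annulus now shows that
\begin{equation}\label{e:mer}
r_i\text{ is conjugate to }\mu_i^{\pm1}\text{ in }\Gamma.
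\end{equation}
In particular, the classes $[r_1],\dots,[r_k]$ form a basis of the abelianization $\Z^k$ of $\Gamma$.

We claim that each power is equal in $\Gamma$ to an integer power of its base.
We have $[\ell(a,b)]=-3[\beta(a,b)]$, and the same for $a_e,b_e$.
Therefore
$$[x]=-[R^2]-3[R^1],\qquad [a]=-[R^6]-3\sum_e[R^4_e].$$
Both classes are primitive.
By Lemma \ref{l:compl}(c), we have $X_j=x^{n(X_j)}$ and $Y_j=a^{n(Y_j)}$ for some integers $n(X_j)$ and $n(Y_j)$.
If $e$ is the equation $t_it_j=t_l$, then
$$[v_e]=-[R^3_e]+n(X_i)[x]+[a].$$
The coefficient at $[R^3_e]$ is $-1$, so this class is primitive as well.
Hence $V_e=v_e^{n(V_e)}$ for some integer $n(V_e)$.
This proves the claim and defines the function $n$.

Let $\varphi\colon F\to\Gamma$ take each generator to the element it defines.
By the claim and \eqref{e:mer}, the element $\varphi(r_i(n))$ is conjugate to $\mu_i^{\pm1}$.
So $\varphi$ induces a surjection $\Z^k\to\Z^k$ of abelianizations, which must be an isomorphism.
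By Lemma \ref{l:compl}(a,b), the map $\varphi$ satisfies the assumptions of Lemma \ref{l:ext}.

Take any homomorphism $G(n)\to\SU(2)$.
By Lemma \ref{l:ext}, the composition $F\to G(n)\to\SU(2)$ equals $\rho\circ\varphi$ for some $\rho\colon\Gamma\to\SU(2)$.
Then $\rho$ kills every $\varphi(r_i(n))$, and hence every meridian.
By Lemma \ref{l:compl}(a), $\rho$ is trivial.
Thus $G(n)$ has no non-trivial homomorphism to $\SU(2)$.
By Lemma \ref{l:pres}(c), the system $\Phi$ has a solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kphi}(b)]
Take $n=0$.
By Lemma \ref{l:pres}(a), the square matrix of exponent sums of $P(0)$ is invertible over $\Z$.
So $W(0)$ is acyclic, and $\partial W(0)$ is a homology sphere.
It contains $K(\Phi)$ by \eqref{e:emb}.

We now construct almost embeddings.
Place $L_1,\dots,L_k$, together with the annuli of Lemma \ref{l:gadget}(a), in disjoint balls in $S^4$.
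The free end of the $i$-th annulus is a meridian at a point of $S_i$.
Let $\Delta_i$ be a small open disk around this point in $L_i$.
Join the meridians to a base point, obtaining elements $\mu_i$ of the group of the complement of $\bigcup_iL_i$.

The quotient of the free group on $\mu_1,\dots,\mu_k$ by all the relations $[\mu_i,g\mu_ig^{-1}]=1$ is nilpotent \cite{Mi}.
So it is finitely presented, and finitely many of these relations suffice to define it.
For each of these finitely many relations, make a finger move of $\Delta_i$ through itself along $g$, avoiding the annuli.
This creates two self-intersections of $\Delta_i$ and imposes the relation on the group of the complement \cite{Ca}.
Let $U$ be the complement of the resulting image of $\bigcup_iL_i$.
The subgroup of $\pi_1U$ generated by the $\mu_i$ is nilpotent, so its $\gamma_c$ is trivial for some $c$.

Number the generators of $F$ as $z_1,\dots,z_k$.
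The endomorphism $z_i\mapsto r_i(0)$ of $F/\gamma_cF$ is bijective on the abelianization, so it is an automorphism.
Composing its inverse with $z_i\mapsto\mu_i$, we get a homomorphism $F\to\pi_1U$ that takes $r_i(0)$ to $\mu_i$.
Realize it by a map $T\to U$ that is constant on the powers.
Then $r_i$ is homotopic in $U$ to the free end of the $i$-th annulus.

This gives a map $f\colon K(\Phi)\to S^4$.
By general position we may assume that $f$ is injective apart from finitely many double points of two types:
\begin{itemize}
\item both preimages lie in the same disk $\Delta_i$;
\item each preimage lies in an open 2-cell of $T$ or in an open annulus.
\end{itemize}

Take any subdivision of $K(\Phi)$.
The disks $\Delta_i$, the open 2-cells of $T$ and the open annuli are disjoint connected surfaces, each open in $K(\Phi)$.
So we can compose $f$ with a homeomorphism of $K(\Phi)$ supported in these surfaces to achieve the following: in each surface, all preimages of double points lie in the interior of one triangle.
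The closures of the 2-cells and of the annuli contain $o$, so for them we can choose a triangle with vertex $o$.
Now any two distinct points with the same image are interior to triangles that have a common vertex.
Hence $f$ is an almost embedding of the subdivision.
Its image misses a point of $S^4$.
\end{proof}

\section{Homomorphisms to $\SU(2)$: proofs of Lemmas \ref{l:ext} and \ref{l:pres}}\label{s:su2}

We identify $\SU(2)$ with the group $S^3$ of unit quaternions.
Two unit quaternions are conjugate if and only if their real parts are equal.

We use the following facts on real algebraic sets.
The Zariski closure of a semialgebraic set has the same dimension as the set \cite[\S2.8]{BCR}.
In a semialgebraic triangulation of a compact real algebraic set of dimension $D$, the sum of all $D$-simplices is a cycle modulo 2 (Borel--Haefliger; see \cite[\S11.1, \S11.3]{BCR}).

\begin{proof}[Proof of Lemma \ref{l:ext}]
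Let $y_1,\dots,y_k$ be the images in $\Gamma$ of a basis of $F$.
They generate the abelianization of $\Gamma$.
So there are $z_1,\dots,z_m\in[\Gamma,\Gamma]$ such that the $y_i$ and the $z_j$ generate $\Gamma$.
The set $\Hom(\Gamma,S^3)\subset(S^3)^{k+m}$ is a compact real algebraic set.
Denote the trivial homomorphism by $\mathbf 1$.
We have to prove that the restriction map
$$p\colon\Hom(\Gamma,S^3)\to\Hom(F,S^3)=(S^3)^k$$
is surjective.
Since $\varphi(F)$ normally generates $\Gamma$, we have $p^{-1}(\mathbf 1)=\{\mathbf 1\}$.

\emph{Step 1: $p$ is a local homeomorphism at $\mathbf 1$.}
Write $z_j=u_j(y,z)$ in $\Gamma$, where each word $u_j$ is a product of commutators.
Put
$$\Gamma':=\langle y_1,\dots,y_k,z_1,\dots,z_m\mid z_j=u_j(y,z),\ j=1,\dots,m\rangle.$$
Then $\varphi$ factors as $F\to\Gamma'\to\Gamma$, and the second map is surjective.
The first map is surjective on abelianizations, hence on all lower central quotients.
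The composition is bijective on these quotients.
So the second map is injective on them.
This means that
$$\ker(\Gamma'\to\Gamma)\subset\bigcap_c\gamma_c\Gamma'.$$

The differential of each map $u_j\colon(S^3)^{k+m}\to S^3$ at $\mathbf 1$ is zero.
Apply the analytic implicit function theorem to the equations $z_j=u_j(y,z)$.
It shows that near $\mathbf 1$ the set $\Hom(\Gamma',S^3)$ is the graph of a real analytic function $z=z(y)$, defined on a connected neighbourhood $O$ of $\mathbf 1\in(S^3)^k$.
Denote by $\rho_y\colon\Gamma'\to S^3$ the homomorphism corresponding to $y\in O$.

For each fixed $g\in\Gamma'$ the function $\rho_y(g)-1$ is analytic in $y$ and vanishes at $y=\mathbf 1$.
Unit quaternions satisfy
$$|qq'q^{-1}q'^{-1}-1|=|qq'-q'q|\le2\,|q-1|\,|q'-1|.$$
By induction on $c$, if $g\in\gamma_c\Gamma'$, then $\rho_y(g)-1$ vanishes to order at least $c$ at $y=\mathbf 1$.
So for $g\in\ker(\Gamma'\to\Gamma)$ this function vanishes to infinite order, and hence is zero on $O$.
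Thus every $\rho_y$ factors through $\Gamma$.
Therefore $\Hom(\Gamma,S^3)$ coincides near $\mathbf 1$ with the graph of $z(y)$.

\emph{Step 2: $p$ is surjective.}
Intersect $\Hom(\Gamma,S^3)$ with a small open ball centred at $\mathbf 1$.
By Step 1 this is a semialgebraic set of dimension $3k$.
Its Zariski closure $Z\subset\Hom(\Gamma,S^3)$ is a compact algebraic set of dimension $3k$, which coincides with $\Hom(\Gamma,S^3)$ near $\mathbf 1$.
Let $[Z]\in H_{3k}(Z;\Z_2)$ be the class of the sum of all $3k$-simplices of $Z$.
Consider the commutative diagram, with coefficients $\Z_2$:
$$\begin{array}{ccc}
H_{3k}(Z)&\longrightarrow&H_{3k}(Z,\,Z-\mathbf 1)\\
\big\downarrow{\scriptstyle p_*}&&\big\downarrow{\scriptstyle p_*}\\
H_{3k}\big((S^3)^k\big)&\longrightarrow&H_{3k}\big((S^3)^k,\,(S^3)^k-\mathbf 1\big).
\end{array}$$
The right arrow is defined because $p^{-1}(\mathbf 1)=\{\mathbf 1\}$.
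It is an isomorphism by Step 1 and excision.
The top arrow takes $[Z]$ to a non-zero class, because $Z$ is a $3k$-manifold near $\mathbf 1$.
Hence $p_*[Z]\ne0$.
A connected closed manifold with a point deleted has no top homology.
So $p(Z)=(S^3)^k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:pres}]
(a) In the abelianization, the relators $R^1$ and $R^4_e$ give $a=b$ and $a_e=b_e$.
So all the words $\ell$ vanish.
Then $R^2$ and $R^6$ kill $x$ and $a$, the relators $R^3_e$ kill the $v_e$, and the relators $R^5_e$ kill the $a_e$.

For (b) and (c), note that $R^1$, $R^2$ and the $R^3_e$ imply that $x$ commutes with $a$, and that $v_e=x^{n(X_i)}a$.
So these relators imply $w_e=x^{p_e}a^{q_e}$, where
$$(p_e,q_e):=\begin{cases}
\big(n(X_i)-1,\ 0\big)&\text{if $e$ is }t_i=1,\\
\big(n(X_i)+n(X_j)-n(X_l),\ 0\big)&\text{if $e$ is }t_i+t_j=t_l,\\
\big(n(V_e)n(X_i)-n(X_l),\ n(V_e)-n(Y_j)\big)&\text{if $e$ is }t_it_j=t_l.
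\end{cases}$$

(b) Given a solution, put $n(X_j)=n(Y_j):=t_j$, and put $n(V_e):=t_j$ if $e$ is $t_it_j=t_l$.
Then all the pairs $(p_e,q_e)$ are zero.
By (M1) we can replace each $R^5_e$ by $a_e$, and then cancel the $a_e$ by (M2).
Now $R^4_e$ has become $b_e^{-1}$, so we cancel the $b_e$.
In the same way we cancel $a$ using $R^6$, then $b$ using $R^1$, then $x$ using $R^2$, and finally the $v_e$ using the $R^3_e$.

(c) Take any $n$, and suppose first that all the pairs $(p_e,q_e)$ are zero.
The equation $t_1=1$ gives $n(X_1)=1$.
The equations $t_1t_j=t_j$ then give $n(X_j)=n(Y_j)$.
So $t_j:=n(X_j)$ is a solution of $\Phi$, contrary to the assumption.
Hence $(p,q):=(p_e,q_e)\ne(0,0)$ for some $e$, which we now fix.

We use the well-known representations of the trefoil group (cf.\ \cite{Kl}).

\smallskip
$(*)$ \emph{If $\xi\in S^3$ and $|\operatorname{Re}\xi|\le\frac{\sqrt3}2$, then there is $\eta\in S^3$ such that $\beta(\xi,\eta)=1$ and $\ell(\xi,\eta)=-\xi^{-6}$.}
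\smallskip

Indeed, take unit imaginary quaternions $u,u'$, and put $t:=\frac12+\frac{\sqrt3}2u'$.
Then $u^2=t^3=-1$.
For $\xi:=t^{-1}u$ and $\eta:=u^{-1}t^2$ we have $\xi\eta=t$ and $\xi\eta\xi=u=\eta\xi\eta$.
So $\beta(\xi,\eta)=1$ and $\ell(\xi,\eta)=-\xi^{-6}$.
The real part $\frac{\sqrt3}2\langle u,u'\rangle$ of $\xi$ takes all values in $[-\frac{\sqrt3}2,\frac{\sqrt3}2]$, and $(*)$ follows by conjugation.

Below, $\theta\in[\frac\pi6,\frac{5\pi}6]$ is a parameter to be chosen, and letters denote their images in $S^3$.
Put
$$a_e:=\exp(i\theta),\qquad a:=-\exp(-6i\theta).$$
By $(*)$, choose $b_e$ such that $\beta(a_e,b_e)=1$ and $\ell(a_e,b_e)=a$.
Suppose that we can choose $\theta$, $b$ and $x$ so that $R^1$ and $R^2$ hold and
\begin{equation}\label{e:angle}
\exp(i\theta)=x^pa^q.
\end{equation}
Then we define all the $v_f$ by the relators $R^3_f$, and we put $a_f=b_f:=w_f$ for $f\ne e$.
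Since $\beta(a_f,a_f)=\ell(a_f,a_f)=1$, all the relators hold.
The homomorphism is non-trivial because $a_e\ne1$.
It remains to make the choice.

\begin{itemize}
\item \emph{Case $q\ne0$.}
Put $b:=a$ and $x:=1$.
Then \eqref{e:angle} reads $\exp(i(6q+1)\theta)=(-1)^q$.
Consecutive solutions $\theta$ differ by $\frac{2\pi}{|6q+1|}\le\frac{2\pi}5$.
So one of them lies in the interval $[\frac\pi6,\frac{5\pi}6]$, whose length is $\frac{2\pi}3$.

\item \emph{Case $q=0$, $p\ne0$.}
Restrict $\theta$ to the interval $[\frac{7\pi}{36},\frac{11\pi}{36}]$, whose length is $\frac\pi9$.
Then $|\operatorname{Re}a|=|\cos6\theta|\le\frac{\sqrt3}2$.
By $(*)$, choose $b$ such that $\beta(a,b)=1$ and $\ell(a,b)=-a^{-6}$.
Put $x:=-a^{-6}=-\exp(36i\theta)$.
Then \eqref{e:angle} reads $\exp(i(1-36p)\theta)=(-1)^p$.
Consecutive solutions differ by at most $\frac{2\pi}{35}<\frac\pi9$, so one of them lies in our interval.\qedhere
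\end{itemize}
\end{proof}

\section{The meridian gadget: proof of Lemma \ref{l:gadget}}\label{s:gadget}

Let $\Lambda$ be the 2-skeleton of the 6-simplex.
Take a triangle $\sigma$ of $\Lambda$, and let $S\subset\Lambda$ be the boundary of the tetrahedron spanned by the other four vertices.
The following facts go back to van Kampen \cite{vK}; see \cite[Lemma 6]{FKT} and \cite[Proposition 4.1 and its proof]{FK}.
\begin{itemize}
\item[(K1)] There is a map $\Lambda\to S^4$ that is injective apart from one transverse double point. This point is an intersection of $\Int\sigma$ with the interior of a triangle of $S$.
\item[(K2)] For every embedding $\Lambda-\Int\sigma\to S^4$, the linking number of $\partial\sigma$ and $S$ is odd.
\end{itemize}

\paragraph{Definition of $L$.}
Take the map from (K1), and write $\sigma$ and $S$ also for their images.
Choose coordinates $(y_1,y_2,y_3,y_4)\in[-4,4]^4$ near the double point.
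We choose them so that the image of $\Lambda$ meets this cube in the part $\{y_3=y_4=0\}$ of $S$ and the part $\{y_1=y_2=0\}$ of $\sigma$.
With $I:=[-1,1]$, define
\begin{itemize}
\item the disk $D_2:=[1,3]\times I\times0\times0\subset S$;
\item the disk $D_1$, the closure of $S-D_2$;
\item the disk $D_3$, the closure of $\partial\big([1,3]\times I\times[0,2]\times0\big)-D_2$;
\item the 2-sphere $\Omega:=\partial\big([0,2]\times0\times I\times I\big)$;
\item the disk $E:=0\times0\times I\times I\subset\Omega\cap\sigma$ and the circle $C:=\partial E$.
\end{itemize}
Let $L\subset S^4$ be the union of $D_3$, $\Omega$ and the image of $\Lambda$, triangulated so that all these sets are subcomplexes.

The union $\Theta:=D_1\cup D_2\cup D_3$ is a theta.
The sphere $\Omega$ meets $\Theta$ in exactly three points:
$$(0,0,0,0)\in\Int D_1,\qquad(2,0,0,0)\in\Int D_2,\qquad(1,0,1,0)\in\Int D_3.$$
The disk $E$ meets $\Theta$, and hence $S$, only in the first of them.

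\begin{proof}[Proof of Lemma \ref{l:gadget}]
(a) Take the embedding just described and the annulus $[-1,0]\times0\times\partial(I\times I)$.

(b) Consider an arbitrary embedding $L\subset S^4$, and put $\Gamma:=\Gamma(\Theta)$.
A small 2-sphere linking an edge of the circle $\partial D_1$ meets each $D_j$ once.
So there are meridians $\mu_j\in\Gamma$ of the disks $D_j$ such that
$$\mu_1\mu_2\mu_3=1.$$
By Lemma \ref{l:compl}(a), the elements $\mu_1,\mu_2$ normally generate $\Gamma$.
The abelianization of $\Gamma$ is $H^2(\Theta)\cong\Z^2$, so their classes form a basis of it.

The three times punctured sphere $\Omega-\Theta$ gives elements $\alpha_1,\alpha_2,\alpha_3\in\Gamma$ such that
$$\alpha_1\alpha_2\alpha_3=1.$$
Here $\alpha_j$ goes around the point $\Omega\cap D_j$, and $\alpha_1$ is conjugate to $C^{\pm1}$.
By Lemma \ref{l:compl}(d), the element $\alpha_j$ is conjugate to $\mu_j^{\lambda_j}$ for some integer $\lambda_j$.
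In the abelianization we get
$$(\lambda_1-\lambda_3)[\mu_1]+(\lambda_2-\lambda_3)[\mu_2]=0.$$
Hence $\lambda_1=\lambda_2=\lambda_3=:\lambda$.

The meridian $\mu_1$ has linking number $\pm1$ with $S=D_1\cup D_2$.
So the linking number of $C$ and $S$ is $\pm\lambda$.
The annulus $\sigma-\Int E$ joins $C$ to $\partial\sigma$ outside $S$, and $L$ contains a copy of $\Lambda-\Int\sigma$.
By (K2), $\lambda$ is odd.

Suppose that $|\lambda|\ge3$.
Put $\theta:=2\pi/\lambda$, so that $\sin\theta\ne0$.
For unit imaginary quaternions $u_1,u_2$, the elements $q_j:=\cos\theta+u_j\sin\theta$ satisfy $q_j^\lambda=1$.
The real part of $q_1q_2$ is $\cos^2\theta-\langle u_1,u_2\rangle\sin^2\theta$, which takes infinitely many values.
So we can choose $u_1,u_2$ such that $(q_1q_2)^\lambda\ne1$.

By Lemmas \ref{l:compl}(b) and \ref{l:ext}, there is a homomorphism $\rho\colon\Gamma\to S^3$ with $\rho(\mu_1)=q_1$ and $\rho(\mu_2)=q_2$.
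Then $\rho(\alpha_1)=\rho(\alpha_2)=1$, while $\rho(\alpha_3)$ is conjugate to $(q_1q_2)^{-\lambda}\ne1$.
This contradicts $\alpha_1\alpha_2\alpha_3=1$.
Hence $\lambda=\pm1$.
\end{proof}

\end{document}
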